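\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sU}{\mathsf U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\uN}{\underline N}
\newcommand{\uH}{\underline H}
\newcommand{\tN}{\tilde{\underline N}}
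\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gdim}{grdim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Balanced Loewy series for tilting modules at arbitrary roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every indecomposable tilting module for a quantum group at a complex root of unity has exactly one balanced semisimple filtration. No condition is placed on the order of the root of unity or on the highest weight. The filtration is the monodromy filtration of the quantum Casimir operator, it is a Loewy series, and its layers are given by parabolic Kazhdan--Lusztig polynomials. We first show that each block reappears at roots of unity of arbitrarily large order. We then prove a hard Lefschetz theorem for the Casimir operator at large order. The character formulae of Lusztig and Soergel follow at every root of unity.
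\end{abstract}

\maketitle

\section*{Introduction}

Let $U_\zeta$ be Lusztig's quantum group for a simple complex Lie algebra at a root of unity $\zeta\in\CC$, and let $T(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$. This paper describes the layer structure of $T(\lambda)$.

Andersen and Kaneda \cite{AKa} proved that regular projective tilting modules are rigid, and found non-rigid tilting modules in type $B_2$. The radical series of a non-rigid tilting module is not self-dual. Hazi \cite{Hazi} proposed a substitute, the \emph{balanced semisimple filtration}. This is a self-dual filtration with semisimple layers which induces on each Weyl subquotient a filtration with the layers predicted by Kazhdan--Lusztig theory (Definition~\ref{def:bal}). He constructed one when $\zeta$ has odd order and $\lambda$ is regular, taking the character formulae of Lusztig and Soergel as input. Regular weights exist only if the order of $\zeta$ is at least the Coxeter number. The construction also involves choices, and it does not show that the filtration has minimal length.

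We remove all the hypotheses and identify the filtration. Let $\eta$ be the suitably scaled logarithm of the unipotent part of the quantum Casimir operator (the ribbon twist). The polynomials $n_{\mu,\lambda}$, $m^{\mu,\nu}$ and $t_{\nu,\lambda}=\sum_\mu n_{\mu,\lambda}\overline{m^{\mu,\nu}}$ are defined in Section~\ref{sec:KL}.

\begin{mainthm}
Let $\zeta$ be any complex root of unity, $\lambda$ any dominant weight, and $T=T(\lambda)$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $T$ has exactly one balanced semisimple filtration $\{T_i\}$. It is the monodromy filtration of $\eta$. That is, $\eta T_i\leq T_{i-2}$, and on the layers $T^i=T_i/T_{i-1}$ the map $\eta^i\colon T^i\to T^{-i}$ is an isomorphism for all $i\geq0$.
\item $[T^i:L(\nu)]$ is the coefficient of $v^i$ in $t_{\nu,\lambda}$.
\item The filtration is a Loewy series. The Loewy length of $T$ is $2a+1$, where
\[a=\max\{k:\eta^kT\neq0\}=\max_\nu\deg t_{\nu,\lambda}.\]
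\item $(T:\Delta(\mu))=n_{\mu,\lambda}(1)$ and $[\Delta(\mu):L(\nu)]=m^{\mu,\nu}(1)$ for all dominant $\mu,\nu$.
\end{enumerate}
\end{mainthm}

For example, the $B_2$ module $T(9)$ of \cite{AKa,Hazi} has the layers
\[
\begin{array}{c}
2\ \ 5\\ 1\ \ 3\ \ 3\ \ 6\ \ 7\\ 2\ \ 2\ \ 4\ \ 5\ \ 5\ \ 9\\ 1\ \ 3\ \ 3\ \ 6\ \ 7\\ 2\ \ 5
\end{array}
\]
The theorem says that $\eta^2$ carries the first row isomorphically onto the last, and that $\eta$ carries the second onto the fourth. It also says that no filtration with semisimple layers is shorter.

Part (iv) was known when the Kazhdan--Lusztig equivalence is available \cite{KL,KT,Soe1,Soe2}, and for odd order above the Coxeter number \cite{ABG,BY}. In the first of these ranges, semisimple filtrations for singular weights can also be extracted from the Koszul gradings of \cite{SVV}. To our knowledge the uniqueness, the description by $\eta$ and the resulting formula for the Loewy length are new even for regular weights, and (iv) has not been proved before for all roots of unity. We use neither the Kazhdan--Lusztig equivalence nor either character formula.

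Several ideas are borrowed. Deformed Verma flags were described by lattices by Fiebig \cite{Fie}, following Soergel. Losev \cite{Los} carried this out for the mixed quantum group of \cite{Gai} at odd roots of unity, comparing categories through full embeddings with the same image; see also \cite{Situ,Vu}. Sections~\ref{sec:verma} and~\ref{sec:change} follow that strategy, with a Whittaker functor in the style of \cite{Sev}. Proposition~\ref{prop:whit} is what makes it work at every order. The antispherical description of tilting modules is modelled on \cite{RW}. Part (i) is an analogue of Gabber's theorem on monodromy and weights \cite{BB}.

After two preliminary sections we reduce to roots of unity of large order. Section~\ref{sec:graded} then grades the tilting modules and proves hard Lefschetz for $\eta$, and the final section deduces the theorem. We make no claims about algebraic groups in positive characteristic.

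\section{Quantum groups at roots of unity}

Let $\Phi$ be an irreducible root system in a Euclidean space $E$, with short roots of squared length $2$, simple roots $\alpha_1,\dots,\alpha_r$, Weyl group $W$, weight lattice $X$ and dominant weights $X^+$. Let $U_\cA$ be Lusztig's form over $\cA=\ZZ[q^{\pm1}]$, with the conventions of \cite{Jan1}, and let $U_\zeta$ be its specialization at $q=\zeta$. Write $l$ for the order of $\zeta^2$ and $l_\beta$ for the order of $\zeta^{(\beta,\beta)}$, where $\beta\in\Phi$. All modules are $X$-graded, and $U_\zeta$-modules are finite-dimensional of type $\mathbf 1$.

Attach to $\mu\in X$ the point $p_\mu=(\mu+\rho)/l\in E$. The affine Weyl group $\cW$ is generated by the reflections in the hyperplanes
\[\langle z,\beta^\vee\rangle=c,\qquad \beta\in\Phi^+,\ c\in(l_\beta/l)\ZZ.\]
It preserves $X/l$. The dot action is defined by $p_{w\cdot\mu}=wp_\mu$. Let $C$ be the dominant alcove with $0\in\overline C$. For $p\in\overline C\cap X/l$, let $\cB_p$ be the category of modules whose composition factors $L(\mu)$ satisfy $p_\mu\in\cW p$. We call $\cB_p$ a block.

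Fix a linear function $f\colon E\to\mathbb R$ which is positive on $\Phi^+$ and injective on $\mathbb QX$. From now on points and weights are \emph{totally ordered} by $f$.

Put $A=\CC[[\hbar]]$ and $\KK=\CC((\hbar))$, and let $q$ act as $\zeta e^{\hbar/l}$. We fix a logarithm of $\zeta$, so that rational powers of $q$ make sense. A \emph{$U_A$-lattice} is a $U_A$-module which is free of finite rank over $A$. The following standard facts hold at every root of unity \cite{APW,AP,And,Lus}; see \cite[II.E, II.H]{Jan2} for an exposition.

\begin{enumerate}[label=(Q\arabic*)]
\item The $U_\zeta$-modules form the direct sum of the $\cB_p$. Each $\cB_p$ is a highest weight category with modules $L(\mu),\Delta(\mu),\nabla(\mu),T(\mu)$ and a contravariant duality fixing $L(\mu)$ and $T(\mu)$. Tensor products of tilting modules are tilting.
\item The modules $\Delta(\mu),\nabla(\mu),T(\mu)$ lift to $U_A$-lattices. Hom spaces between tilting lattices are free and commute with reduction modulo $\hbar$. Among $\nabla$-filtered lattices, the tilting lattices are the $\Ext^1$-projective ones. Finite-dimensional $U_\KK$-modules are semisimple, with simple objects $\Delta_\KK(\mu)$.
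\item In an integrable module, a vector of weight $0$ killed by all $E_i^{(n)}$, $n>0$, is invariant.
\end{enumerate}

The quantum Casimir operator \cite[6.1]{Lus} is a natural automorphism of integrable modules, defined over $A$. We normalize it to act on $\Delta_\KK(\mu)$ by
\[q^{|\mu+\rho|^2}=\zeta^{|\mu+\rho|^2}\exp(l\hbar|p_\mu|^2).\]
The first factor is constant on $\cW$-orbits. On $U_\zeta$-modules let $\eta$ be $1/l$ times the logarithm of the unipotent part of this operator. It is a natural nilpotent endomorphism. On the reduction of a lattice,
\begin{equation}\label{eq:eta}
\eta\text{ is the reduction of the operator acting on each }\Delta_\KK(\mu)\text{ by }\hbar|p_\mu|^2.
\end{equation}

\section{Kazhdan--Lusztig combinatorics}\label{sec:KL}

We follow the notation of \cite{Soe1,Hazi}. The Hecke algebra of $\cW$ has the Kazhdan--Lusztig basis $\uH_x$, with $\uH_s=H_s+v$. The antispherical module $\mathcal N$ has a standard basis $N_x$ indexed by $\cW^+=\{x:xC\text{ is dominant}\}$, and two self-dual bases
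\[\uN_x\in N_x+\sum_{y}v\ZZ[v]N_y,\qquad \tN_x\in N_x+\sum_{y}v^{-1}\ZZ[v^{-1}]N_y.\]
Define polynomials by $\uN_x=\sum_y n_{y,x}N_y$ and $N_x=\sum_y\overline{m^{x,y}}\,\tN_y$. Recall that $N_e\uH_x$ is $\uN_x$ if $x\in\cW^+$ and is $0$ otherwise.

Fix $p\in\overline C\cap X/l$. Its stabilizer is a finite parabolic subgroup $\cW_J$, with longest element $w_J$. The dominant weights $\mu$ with $p_\mu\in\cW p$ correspond to the cosets $x\cW_J$ contained in $\cW^+$. Let $\check\mu$ and $\hat\mu$ be the shortest and longest elements of the coset. A coset whose longest element lies in $\cW^+$ is contained in $\cW^+$. Put
\[N_\mu=N_{\check\mu}\uH_{w_J},\quad \uN_\mu=\uN_{\hat\mu},\quad \tN_\mu=\tN_{\check\mu}\uH_{w_J},\quad n_{\mu,\lambda}=n_{\hat\mu,\hat\lambda},\quad m^{\mu,\nu}=m^{\check\mu,\check\nu}.\]
For weights in different orbits these polynomials are $0$. The next lemma extends Hazi's self-duality lemma to singular weights.

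\begin{lem}\label{lem:KL}
We have $\uN_\lambda=\sum_\mu n_{\mu,\lambda}N_\mu$ and $N_\mu=\sum_\nu\overline{m^{\mu,\nu}}\,\tN_\nu$. The polynomial $t_{\nu,\lambda}=\sum_\mu n_{\mu,\lambda}\overline{m^{\mu,\nu}}$ is self-dual. With $\pi_J=\sum_{u\in\cW_J}v^{2\ell(u)}$,
\begin{equation}\label{eq:piJ}
\sum_{x\in\cW^+}n_{x,\hat\lambda}\,n_{x,\hat\lambda'}=\pi_J\sum_\mu n_{\mu,\lambda}\,n_{\mu,\lambda'}.
\end{equation}
\end{lem}

\begin{proof}
For $u\in\cW_J$ we have $N_{\check\mu u}\uH_{w_J}=v^{-\ell(u)}N_\mu$, while $N_x\uH_{w_J}=0$ if $x\cW_J\not\subset\cW^+$. So the elements $N_\mu=\sum_uv^{\ell(w_J)-\ell(u)}N_{\check\mu u}$ form a basis of $\mathcal N\uH_{w_J}$. This submodule contains $\uN_{\hat\lambda}$, which gives the first formula and \eqref{eq:piJ}.

If $y$ is not of the form $\check\nu$, then $\tN_y\uH_{w_J}$ is self-dual and lies in $\sum_\mu v^{-1}\ZZ[v^{-1}]N_\mu$, so it is zero. Multiplying the expansion of $N_{\check\mu}$ by $\uH_{w_J}$ gives the second formula. Finally, $t_{\nu,\lambda}$ is a coefficient of the self-dual element $\uN_\lambda$ in the self-dual basis $\{\tN_\nu\}$.
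\end{proof}

\section{Deformed Verma modules}\label{sec:verma}

\subsection*{The mixed quantum group}

Let $\mathsf V$ be the space of complex functions of $z\in E$ spanned by $|z|^2$, the linear functions, and the constant function $1$, which we call $\hbar$. We regard a root $\alpha$ as the linear function $(\alpha,z)$. For the reflection $t\in\cW$ in the hyperplane $\langle z,\beta^\vee\rangle=c$, put $\alpha_t=\beta^\vee-c\hbar$. These elements, with suitable signs, are the roots of a Kac--Moody realization of $\cW$ on $\mathsf V$. The functions $\xi_p=|z-p|^2$ satisfy $w\xi_p=\xi_{wp}$.

Let $R=\operatorname{Sym}\mathsf V$, with $\mathsf V$ in degree $2$. Let $S$ be its completion at the augmentation ideal $R_+$, and let $Q$ be the fraction field of $S$. Killing $|z|^2$ and the linear functions gives a surjection $S\to A$, which sends $\xi_p$ to $\hbar|p|^2$.

Let $\sU^-\subset U^-_\cA$ be the $\cA$-lattice dual to $U^+_\cA$ under the Drinfeld pairing $(-,-)$ of \cite[6.12]{Jan1}. It is an algebra with a PBW basis in the rescaled root vectors $\tilde F_\beta=(q_\beta-q_\beta^{-1})F_\beta$. The Levendorskii--Soibelman relations hold over $\cA$ \cite[\S4]{Kim}, so every specialization of $\sU^-$ to a field is a domain. The mixed quantum group is the Hopf subalgebra $\sU=\sU^-\cdot\cA[K_i^{\pm1}]\cdot U_\cA^+$ of $U_\cA$.

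Let $\cO$ be the category of $X$-graded $S\otimes_\cA\sU$-modules, with weights bounded above, on which $K_\alpha$ acts in weight $\mu$ by $q^{(\alpha,\mu)}e^{-\alpha}$. It contains the $U_A$-lattices and is stable under tensoring with them. The Verma module $M(\mu)$ is free over $S\otimes\sU^-$ on a generator $v_\mu$. Write $\Sing_\mu M$ for the space of \emph{singular} vectors of weight $\mu$, meaning those killed by all $E_i^{(n)}$ with $n>0$.

Below, $\fp$ always denotes a prime of $S$ of height one, and $\Lambda$ is $S$ or $S_\fp$. Let $\cO^\Delta_\Lambda$ be the category of modules with a finite filtration by modules $M(\mu)\otimes\Lambda$. Such a filtration can always be arranged with the higher weights at the bottom.

\begin{lem}\label{lem:det}
Verma modules over $Q$ are simple and have no extensions between them. For $\mu\ne\mu'$, the module $\Sing_\mu(M(\mu')\otimes Q/S_\fp)$ has length one if $\fp=(\alpha_t)$ for a reflection $t$ with $p_\mu=tp_{\mu'}<p_{\mu'}$. Otherwise it is zero.
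\end{lem}

\begin{proof}
Consider the pairing $U^+_{\cA,\gamma}\times M(\mu')_{\mu'-\gamma}\to M(\mu')_{\mu'}=S$. By \cite[Proposition 1.9]{DK}, its determinant is, up to a monomial in the $K_i$ and a factor in $\mathbb Q(q)^\times$, the value on $v_{\mu'}$ of
\[\prod_{\beta\in\Phi^+}\prod_{n\geq1}\bigl(K_\beta^2q^{2(\rho,\beta)-n(\beta,\beta)}-1\bigr)^{\mathcal P(\gamma-n\beta)}.\]
Here $\mathcal P$ is Kostant's partition function. The leading coefficient of the determinant, as a polynomial in the $K_i$, is the determinant of the Drinfeld pairing up to a unit. This is a unit by the definition of $\sU^-$, so the formula holds up to a unit of $S$. In particular the determinant is non-zero. Verma modules over $Q$ are therefore simple and equal to dual Verma modules, which gives the first claim.

Put $k=\langle\mu'+\rho,\beta^\vee\rangle-n$. The factor indexed by $(\beta,n)$ equals
\[\zeta^{k(\beta,\beta)}\exp\bigl((\beta,\beta)(k\hbar/l-\beta^\vee)\bigr)-1.\]
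It is a unit unless $l_\beta\mid k$. In that case it is a unit multiple of $\alpha_t$, where $t$ is the reflection with $tp_{\mu'}=p_{\mu'-n\beta}$.

Let $I$ be the kernel of the pairing on $M(\mu')\otimes Q/S_\fp$. It is a submodule containing all singular vectors of weight other than $\mu'$, and the length of $I_{\mu'-\gamma}$ is the $\fp$-adic valuation of the determinant. So $I=0$ unless $\fp$ is one of the above $(\alpha_t)$, and then this length is $\mathcal P(\gamma-n\beta)$. The top weight space of $I$ then has length one and is singular. It generates a Verma module over the residue field of $\fp$, because $\sU^-$ specializes to a domain. By comparing lengths, this Verma module is all of $I$. It is simple by the determinant formula, since $t$ moves its point upwards.
\end{proof}

\subsection*{Whittaker coinvariants}

For $\gamma=\sum n_i\alpha_i$ put $E^{(\gamma)}=E_1^{(n_1)}\cdots E_r^{(n_r)}$. For $u\in\sU^-_{-\gamma}$ put $\psi(u)=(u,E^{(\gamma)})$. The coproduct formula for divided powers shows that
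\[\psi(uu')=q^{b(\gamma,\gamma')}\psi(u)\psi(u')\qquad(u\in\sU^-_{-\gamma},\ u'\in\sU^-_{-\gamma'})\]
for a bilinear form $b$, which we extend to $\mathbb QX$. For $M\in\cO$ define
\[\VV M=M\big/\bigl\langle\, um-q^{-b(\gamma,\nu)}\psi(u)m\ :\ u\in\sU^-_{-\gamma},\ m\in M_\nu\,\bigr\rangle,\]
and let $\omega\colon M\to\VV M$ be the projection. The functor $\VV$ commutes with base change and satisfies $\VV M(\mu)=S$. It is exact on $\cO^\Delta_\Lambda$, since short exact sequences there split over $\Lambda\otimes\sU^-$.

\begin{prop}\label{prop:whit}
Let $M=M(\mu)\otimes_S\CC$. Then $\omega$ does not vanish on any non-zero singular weight vector of $M$.
\end{prop}

\begin{proof}
The Drinfeld pairing identifies $M_{\mu-\gamma}$ with the dual of $U^+_{\zeta,\gamma}$. Under this identification $\omega(\phi)$ is a non-zero multiple of $\phi(E^{(\gamma)})$. The formula for commuting $E_i$ past $U^-$ \cite[6.17]{Jan1} and the $q$-binomial theorem give
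\begin{equation}\label{eq:act}
(E_i^{(n)}\phi)(x)=\sum_{j+k=n}c_{j,k}\,\phi(E_i^{(j)}xE_i^{(k)}),
\end{equation}
where the scalars $c_{j,k}$ are non-zero and independent of $x$.

We use the quantum Frobenius $\Fr\colon U_\zeta^+\to\mathbf f^*$. This is a surjective algebra map sending $E_i^{(n)}$ to $e_i^{(n/l_{\alpha_i})}$ if $l_{\alpha_i}\mid n$, and to $0$ otherwise \cite[35.1.7]{Lus}. In finite type it exists at every root of unity; the few small orders excluded in \cite[35.1.2]{Lus} are covered by \cite{Kan}, see \cite[\S3]{McG}. Up to twisting the product by a bicharacter with values $\pm1$, the algebra $\mathbf f^*$ is $U(\mathfrak n)$ \cite[33.2]{Lus}. Here $\mathfrak n=\operatorname{Lie}N$, and $HN$ is a Borel subgroup of an adjoint group with Weyl group $W$ and maximal torus $H$. Let $Z\subset M$ be the span of the functionals which factor through $\Fr$. By \eqref{eq:act}, $Z$ is stable under $U_\zeta^+$.

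First let $\phi\neq0$ be a singular weight vector in $Z$. View it as a homogeneous functional on $U(\mathfrak n)$, that is, as a regular function on $N$. Taking $n=l_{\alpha_i}$ in \eqref{eq:act} gives $\phi(e_ix)=c_i\phi(xe_i)$ with $c_i\neq0$. Choose $h\in H$ with $\operatorname{Ad}(h)e_i=c_ie_i$ for all $i$. Then the function $gh\mapsto\phi(g)$ on $Nh$ is invariant under conjugation by $N$ and semi-invariant under conjugation by $H$.

Let $g_0=\exp(e_1)\cdots\exp(e_r)$. The element $g_0h$ lies in the Bruhat cell of a Coxeter element with respect to the opposite Borel subgroup. So its centralizer has dimension $r$ \cite[1.4 and 8.8]{St}, and its $HN$-conjugacy class is dense in $Nh$. Hence $\phi(g_0)\neq0$. But $\phi(g_0)=\pm\phi(E^{(\gamma)})$, so $\omega(\phi)\neq0$.

Now let $m\neq0$ be any singular weight vector, and suppose $\omega(m)=0$. Then $I=\sU^-m$ is a submodule on which $\omega$ vanishes, and it is free of rank one over the specialization of $\sU^-$. Put $d=|\Phi^+|$. The weight spaces of $M/I$ of depth at most $n$ have total dimension $O(n^{d-1})$. For $Z$ this dimension grows like $n^d$, because $\dim\mathfrak n=d$. So $I\cap Z\neq0$. A weight vector of maximal weight in $I\cap Z$ is singular, which contradicts the previous paragraph.
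\end{proof}

\begin{lem}\label{lem:split}
For $M\in\cO^\Delta_\Lambda$ and $\mu\in X$, the map
\[\iota\colon M_\mu\to\bigoplus_{i,\,n>0}M_{\mu+n\alpha_i}\oplus\VV M,\qquad m\mapsto\bigl((E_i^{(n)}m)_{i,n},\ \omega(m)\bigr),\]
is a split injection of finite free $\Lambda$-modules.
\end{lem}

\begin{proof}
We need injectivity modulo the maximal ideal. For a Verma module over $S$ this is Proposition~\ref{prop:whit}, and the case of $S_\fp$ follows by localizing the splitting. Both sides are exact in $M$, so the general case follows by induction on the length of a filtration.
\end{proof}

\subsection*{Lattices}

Let $\cV_\Lambda$ be the following category. An object is a finitely generated $\Lambda$-module $Y$ spanning a graded $Q$-vector space $Y_Q=\bigoplus_{p\in X/l}Y^p$. Put $Y_{\geq p}=Y\cap\bigoplus_{p'\geq p}Y^{p'}$, and define $Y_{>p}$ similarly. The \emph{$\fp$-classes} of points are the sets $\{p,tp\}$ if $\fp=(\alpha_t)$, and the singletons for all other $\fp$. We impose two conditions.
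\begin{enumerate}[label=(V\arabic*)]
\item Each $Y_{\geq p}/Y_{>p}$ is free over $\Lambda$.
\item For each height one prime $\fp$ of $\Lambda$, the module $Y_\fp$ is the direct sum of its components along the $\fp$-classes, and $\fp\cdot\mathrm{pr}_p(Y_\fp)\subset Y_\fp$ for every $p$.
\end{enumerate}
Morphisms are graded $Q$-linear maps preserving the lattices. As $Y$ is free, it is the intersection of the $Y_\fp$. So $Y$ is the direct sum of its components along the $\cW$-orbits.

For $M\in\cO^\Delta_\Lambda$, Lemma~\ref{lem:det} gives $M_Q=\bigoplus_\mu M_Q(\mu)\otimes Y^{p_\mu}$. This grades $(\VV M)_Q$.

\begin{thm}\label{thm:V}
The functor $\VV$ is an equivalence $\cO^\Delta_\Lambda\to\cV_\Lambda$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:split} and descending induction on weights show that a weight vector $m\in M_Q$ lies in $M$ if and only if $\omega(U_\cA^+m)\subset\VV M$. So a homomorphism $M_Q\to M'_Q$ carries $M$ into $M'$ if and only if it carries $\VV M$ into $\VV M'$. Thus $\VV$ is fully faithful. Condition (V1) holds by exactness.

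We prove by induction on the size of the support that a lattice satisfying (V1) is in the image if and only if it satisfies (V2). Let $p=p_\mu$ be the lowest point of the support. Either condition passes to $Y'=Y_{>p}$, so we may assume that $Y'=\VV M'$ and that $Y'$ satisfies (V2). Write
\[Y=Y'+\sum_j\Lambda(y_j+e_j),\]
where the $e_j$ form a basis of $Y^p$ and $y_j\in Y'_Q$.

An extension of $M(\mu)\otimes\Lambda$ by $M'$ splits over $Q$, so it is given by an element of $\Sing_\mu(M'_Q/M')$. Every such element occurs. Therefore $Y$ is in the image of $\VV$ if and only if each $y_j$ lies in the image of
\begin{equation}\label{eq:ext}
\omega\colon\Sing_\mu(M'_Q/M')\to Y'_Q/Y'.
\end{equation}
On the other hand, $Y$ satisfies (V2) if and only if, for all $j$ and $\fp$,
\begin{equation}\label{eq:loc}
y_j\in Y'_\fp+\fp^{-1}F_\fp.
\end{equation}
Here $F_\fp$ is the component of $Y'_\fp$ along the $\fp$-class of $p$. It is zero unless $\fp=(\alpha_t)$ with $tp>p$, and then it is concentrated at $tp$.

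Suppose $\Lambda=S_\fp$. By full faithfulness $M'$ decomposes along the $\fp$-classes. By Lemma~\ref{lem:det}, only the summand corresponding to $F_\fp$ contributes to the source of \eqref{eq:ext}, and that source is isomorphic to $\fp^{-1}F_\fp/F_\fp$. The map \eqref{eq:ext} is injective by Lemma~\ref{lem:split}. So its image is $\fp^{-1}F_\fp/F_\fp$, in agreement with \eqref{eq:loc}.

Suppose $\Lambda=S$, and form $\iota$ for $M'$ and $\mu$. An element $y$ lies in the image of \eqref{eq:ext} exactly when the class of $(0,y)$ in $\coker\iota\otimes Q$ lies in $\coker\iota$. This module is free by Lemma~\ref{lem:split}. So the condition can be tested at the primes of height one, where it is \eqref{eq:loc}.
\end{proof}

\section{Changing the root of unity}\label{sec:change}

Let $m$ be a positive integer prime to $6$, and let $\zeta'$ be a root of unity with $l'=ml$. Then $l'_\beta=ml_\beta$, so $\zeta$ and $\zeta'$ define the same group $\cW$ acting on $E$. Define $\mu'$ by $\mu'+\rho=m(\mu+\rho)$, so that $\mu$ and $\mu'$ have the same point. For $c\in\mathbb R$, a superscript $\leq c$ denotes the subcategory of modules all of whose weights $\mu$ satisfy $f(p_\mu)\leq c$.

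\begin{thm}\label{thm:change}
For all $p\in\overline C\cap X/l$ and all $c$ there is an equivalence of highest weight categories from $\cB_p^{\leq c}$ to the corresponding category for $\zeta'$. It takes the label $\mu$ to $\mu'$, and it commutes with $\eta$ on tilting modules.
\end{thm}

\begin{proof}
The part of $\cV_S$ supported on $\cW p$ does not depend on the root of unity. So Theorem~\ref{thm:V} gives an $S$-linear equivalence $\FF$ between the corresponding parts of the two categories $\cO_S^\Delta$, with $\FF M(\mu)=M(\mu')$.

We first extend $\FF$. On $\cO^{\leq c}$ the functor $M\mapsto M_\mu$ is represented by the module induced from $\bigoplus_\gamma S\otimes U^+_{\cA,\gamma}$, where $\gamma$ is subject to $f(p_{\mu+\gamma})\leq c$. This module lies in $\cO^\Delta_S$. Thus $\cO^{\leq c}$ has finitely generated projective generators in $\cO_S^\Delta$. It is the category of modules over them, and it decomposes along the $\cW$-orbits.

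If $M\in\cO_S^\Delta$, then $(\VV M)_{\geq p_\mu}$ comes from the submodule generated by the weight spaces $M_\nu$ with $\nu\geq\mu$. So a morphism in $\cO_S^\Delta$ is onto if and only if it induces a surjection on each of these pieces. Hence $\FF$ and its inverse preserve surjections. An object of $\cO_S^\Delta\cap\cO^{\leq c}$ is projective exactly when all surjections onto it from such objects split. So $\FF$ matches the finitely generated projectives. It therefore extends to an $S$-linear equivalence between the $\cW p$-parts of the two abelian categories $\cO^{\leq c}$.

Next we recognize the dual Weyl lattices. For dominant $\mu$, the module $\Delta_\KK(\mu)$ is the unique simple quotient of $M(\mu)\otimes_S\KK$ among the objects defined over $\KK$. Inside it,
\[\nabla_A(\mu)=\{m:(U_\cA^+m)_\mu\subset Av_\mu\}.\]
Since $\sU$ contains $U_\cA^+$, this is the largest subobject $V$ in $\cO$ such that $\Hom(M(\mu),V)=V_\mu$ equals $Av_\mu$. Both descriptions are categorical. So $\FF\Delta_\KK(\mu)\cong\Delta_\KK(\mu')$ and $\FF\nabla_A(\mu)\cong\nabla_A(\mu')$.

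The $U_A$-lattices form a full subcategory of the objects of $\cO$ defined over $A$, because $\sU$ and $U_\cA$ agree over $\KK$. This subcategory is closed under extensions. Indeed, an extension of $V''$ by $V'$ splits over $\KK$, so it is given by a $\sU$-linear map $V''\to V'\otimes\KK/A$. That map is $U_A$-linear by (Q3), so the extension is a $U_A$-lattice.

It follows that $\FF$ restricts to an equivalence between the exact categories of $\nabla$-filtered lattices. By (Q2), $\FF T_A(\mu)\cong T_A(\mu')$. It commutes with the operator in \eqref{eq:eta}, as $\mu$ and $\mu'$ have the same point. Reducing modulo $\hbar$ gives an equivalence between the categories of tilting modules which respects the labels and $\eta$. Each truncated block has finitely many simple objects, so by Ringel duality \cite{Rin} this extends to an equivalence of highest weight categories.
\end{proof}

\section{Graded tilting modules}\label{sec:graded}

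In this section $l$ is \emph{large}. By this we mean that all $l_\beta>1$, that $p_0=\rho/l$ lies in $C$, and that the relative interior of each wall of $C$ meets $X/l$. For any $l$, this holds for $ml$ once $m$ is large enough.

\subsection*{Translation functors}

Let $p=p_\lambda\in\overline C$ have stabilizer $\cW_J$, and let $\nu$ be the dominant weight in $W\lambda$. Tensoring with $T_A(\nu)$ and projecting to the orbit of $p$ defines an exact functor $\Theta^p$ on the $\cW p_0$-part of $\cO$. The dual lattice defines a biadjoint $\Theta_p$. On $U_\zeta$-modules these are the translation functors to and from $\cB_p$. By the usual lemma on weights \cite[II.7.7]{Jan2} we have $\Theta^pM(w\cdot0)=M(w\cdot\lambda)$. For $p$ in the interior of the $s$-wall, put $\theta_s=\Theta_p\Theta^p$.

If $Y\in\cV_\Lambda$ is supported on $\cW p$, let $g\in R^J=R^{\cW_J}$ act on the right of $Y^{wp}$ by the scalar $w(g)$. Since $tw(g)\equiv w(g)$ modulo $\alpha_t$, condition (V2) shows that $Y$ is stable. The element $\xi_p\in R^J$ separates the points of the orbit. So these $Y$ form a full subcategory of the $(\Lambda,R^J)$-bimodules.

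For $p=p_0$ we need the converse, that an $R$-stable lattice satisfies (V2). Such a lattice splits at $\fp$ according to the congruence classes modulo $\fp$ of the maps $w\colon R\to S$. Suppose $w\neq w'$ are congruent. Then $\fp$ is generated by the non-constant affine function $\xi_{wp_0}-\xi_{w'p_0}$, and $w'w^{-1}$ fixes its zero set pointwise. So $w'w^{-1}$ is a reflection $t$ with $\fp=(\alpha_t)$. The second half of (V2) then follows from stability under $\xi_{p_0}$.

Write $\Res$ for restriction from $R$ to $R^J$, and put $\Ind=-\otimes_{R^J}R$.

\begin{prop}\label{prop:trans}
On $\cO^\Delta_\Lambda$ we have $\VV\Theta^p\cong\Res\VV$ and $\VV\Theta_p\cong\Ind\VV$.
\end{prop}

\begin{proof}
Projection of $T_A(\nu)$ onto its highest weight space gives a map $M\otimes T_A(\nu)\to M$. It commutes with each $u\in\sU^-_{-\gamma}$ up to a power of $q$ which is linear in $\gamma$. After rescaling each weight space $M_\mu$ by a power of $q$ linear in $\mu$, it induces a map on coinvariants. We obtain
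\[\sigma_M\colon\VV\Theta^pM\subset\VV(M\otimes T_A(\nu))\to\VV M,\]
natural in $M\in\cO$ and compatible with base change. It is $R^J$-linear, by naturality over $Q$. By exactness it is enough to show that $\sigma$ is non-zero on each $\overline M(w)=M(w\cdot0)\otimes_S\CC$.

If $w\in W$ and $w\lambda=\nu$, then $\Theta^p\overline M(w)$ is generated by the tensor product of the highest weight vectors, and $\sigma\neq0$. Now let $t$ be a reflection in a hyperplane orthogonal to a simple root $\alpha_i$, with $twp_0<wp_0$. A power of $\tilde F_{\alpha_i}$ gives an injection $j\colon\overline M(tw)\to\overline M(w)$. Then $\Theta^pj$ is also an injection of Verma modules. By Proposition~\ref{prop:whit}, both $\VV j$ and $\VV\Theta^pj$ are isomorphisms. So $\sigma$ is non-zero at $w$ if and only if it is non-zero at $tw$. These reflections generate $\cW$, and the first isomorphism follows.

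Adjunction now gives a natural map $\Ind\VV M\to\VV\Theta_pM$ between finite free $\Lambda$-modules. Over $S_\fp$ condition (V1) is automatic. So $\Ind$ takes values in $\cV_{S_\fp}$ and is left adjoint to $\Res$ there. By Theorem~\ref{thm:V} and uniqueness of adjoints, the map is an isomorphism at every $\fp$. Hence it is an isomorphism.
\end{proof}

\subsection*{Soergel bimodules}

Let $\cS_J$ be the category of singular Soergel $(R,R^J)$-bimodules. Its objects are the summands of sums of shifts of restricted Bott--Samelson bimodules. We write $\Hom^\bullet$ for morphisms of all degrees. We use three published results.

\begin{enumerate}[label=(S\arabic*)]
\item The indecomposable $B_x\in\cS_\emptyset$ has class $\uH_x$ \cite{Har,EW}. Up to shift, the indecomposables of $\cS_J$ are indexed by the cosets $x\cW_J$. If $x$ is longest in its coset, then $\Ind B_{x\cW_J}\cong B_x$, up to a shift depending only on $J$ \cite{Wil}.
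\item Take the quotient of $\cS_\emptyset$ by all $B_x$ with $x\notin\cW^+$. Let $B,B'$ be Bott--Samelson bimodules with classes $\sum a_xN_x$ and $\sum a'_xN_x$ in $\mathcal N$. In the quotient, $\Hom^\bullet(B,B')$ is generated as a left $R$-module by the antispherical double leaves, whose degrees are counted by $\sum_xa_xa'_x$ \cite{LW}.
\item Let $B=B_{x\cW_J}$, and let $D$ be an indecomposable singular Soergel $(R^J,R^W)$-bimodule, both normalized as below. Write $B\otimes_{R^J}D\cong\bigoplus_zH_z\otimes B_z$, with graded vector spaces $H_z$ and indecomposables $B_z$. Modulo maps of positive degree between the $B_z$, multiplication by $\xi_p$ in the middle is an operator of degree $2$ on each $H_z$. Its $i$th power is an isomorphism $H_z^{-i}\to H_z^i$.
\end{enumerate}

Statement (S3) is the relative hard Lefschetz theorem \cite[6.2.10]{BBD}; for the algebraic version without singularities see \cite{EW2}. To see this, let $\mathcal G$ be the Kac--Moody group of our realization, with parabolic subgroups $\mathcal P_J$ and $\mathcal P_W$. We normalize $B$ and $D$ to be the equivariant cohomology of the perverse IC sheaves of Schubert varieties $\Sigma\subset\mathcal G/\mathcal P_J$ and $\Sigma'\subset\mathcal G/\mathcal P_W$. Then $B\otimes_{R^J}D$ is the cohomology of their convolution \cite{Har,BY}. This convolution is the direct image of an IC sheaf under the projective map $\Sigma\tilde\times\Sigma'\to\mathcal G/\mathcal P_W$. The weight $-\xi_p$ is rational and dominant, with stabilizer exactly $\cW_J$. So up to sign it defines an ample class on $\Sigma$. Middle multiplication is the action of the pullback of this class, which is relatively ample.

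\begin{prop}\label{prop:graded}
There is a full functor $\Psi$ from $(\cS_J,\Hom^\bullet)$ to the tilting modules in $\cB_p$. It has homogeneous kernel, and it takes $\Res$ and $\Ind$ to $\Theta^p$ and $\Theta_p$. It sends $B_{\hat\lambda\cW_J}$ to $T(\lambda)$, kills the other indecomposables, and takes right multiplication by $\xi_p$ to $\eta$. For the resulting grading,
\begin{equation}\label{eq:hom}
\gdim\Hom(T(\lambda),T(\lambda'))=\sum_\mu n_{\mu,\lambda}\,n_{\mu,\lambda'},\qquad (T(\lambda):\Delta(\mu))=n_{\mu,\lambda}(1).
\end{equation}
\end{prop}

\begin{proof}
Let $T_A,T'_A$ be tilting lattices, and let $M(0)\to A$ be the surjection onto the trivial module. A morphism $M(0)\otimes T_A\to T'_A$ corresponds to a singular vector of weight zero in a $U_A$-lattice. By (Q3) it factors through $T_A$. So every morphism $M(0)\otimes T_A\to M(0)\otimes T'_A$ induces a morphism $T_A\to T'_A$. Every $g\colon T_A\to T'_A$ arises in this way, from $1\otimes g$. Passing to summands and reducing modulo $\hbar$ gives a full functor to tilting modules. It commutes with translation functors.

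We have $\VV M(0)=S\otimes_RR$. By Proposition~\ref{prop:trans}, for $B\in\cS_J$ the bimodule $S\otimes_RB$ is the image under $\VV$ of a summand of some $M(0)\otimes T_A$. This defines $\Psi$. Since $S$ is flat over $R$,
\[\Hom(S\otimes_RB,S\otimes_RB')=S\otimes_R\Hom^\bullet(B,B').\]
The maximal ideal of $S$ acts by zero on tilting modules, so $\Psi$ is full and kills left multiples by $R_+$.

Right multiplication by $\xi_p$ is a natural endomorphism of the $\cW p$-part of $\cO^\Delta_S$. Through the projectives it extends to all modules in that part of $\cO$. It acts on $M(\mu)$ by $\xi_{p_\mu}$, and hence on $\Delta_\KK(\mu)$ by $\hbar|p_\mu|^2$. By \eqref{eq:eta}, $\Psi$ takes it to $\eta$.

Suppose $p=p_0$. For a simple reflection $s\in W$ the functor $\theta_s$ kills the trivial module. So $\Psi$ kills every $B_x$ with $x\notin\cW^+$. At $v=1$ the functors $\theta_s$ act on Weyl characters as the $\uH_s$ act on the $N_x$. In the notation of (S2) we therefore have
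\[\dim\Hom(\Psi B,\Psi B')=\sum_xa_x(1)a'_x(1).\]
The images of the antispherical double leaves span this space, so they are a basis. Hence $\ker\Psi$ is homogeneous, and the graded dimension is $\sum_xa_xa'_x$. By (S1) and triangularity, for $x,y\in\cW^+$ the module $\Psi B_x$ has character $\uN_x|_{v=1}$, and
\[\gdim\Hom(\Psi B_x,\Psi B_y)=\sum_zn_{z,x}n_{z,y}.\]
For $x=y$ this lies in $1+v\ZZ[v]$, so $\Psi B_x$ is indecomposable. It is therefore $T(x\cdot0)$.

For general $p$, the exact functor $\Theta_p$ is faithful, because $\Theta^p\Theta_p$ multiplies characters by $|\cW_J|$. So $\Psi g=0$ if and only if $\Psi\Ind g=0$, and the kernel is again homogeneous. If $x$ is longest in its coset, then $\Theta_p\Psi B_{x\cW_J}\cong\Psi B_x$ by (S1). This identifies $\Psi B_{x\cW_J}$ and its Weyl multiplicities.

Let $\cT_p=\cS_J/\ker\Psi$. The functors $\Ind$ and $\Res$ descend to these graded categories, together with their adjunctions. Also $\Res\Ind$ is a sum of shifts of the identity with graded multiplicity $\pi_J$. Thus
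\[\sum_xn_{x,\hat\lambda}n_{x,\hat\lambda'}=\pi_J\,\gdim\Hom(T(\lambda),T(\lambda')),\]
and \eqref{eq:piJ} completes the proof.
\end{proof}

\subsection*{Hard Lefschetz}

Let $o$ be the origin of $E$. Its stabilizer is $W$.

\begin{lem}\label{lem:proj}
The block $\cB_o$ is semisimple. Every simple module $L\in\cB_p$ has a projective cover. This cover is tilting, and is a summand of $GL_0$ for some simple $L_0\in\cB_o$ and some composite $G$ of translation functors.
\end{lem}

\begin{proof}
Write $\chi$ for Weyl's character. If $p_\mu\in\cW o$, then $\langle\mu+\rho,\beta^\vee\rangle=k_\beta l_\beta$ with $k_\beta\in\ZZ$. Jantzen's sum formula for $\Delta(\mu)$ holds at all roots of unity \cite{AKu}. Up to sign, its terms are the $\chi(\mu-nl_\beta\beta)$ with $0<n<k_\beta$. The terms $n$ and $k_\beta-n$ are related by $s_\beta$ and cancel. So all Weyl modules in $\cB_o$ are simple, and $\cB_o$ is semisimple.

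The character of $\Theta_pL$ is a non-zero finite sum $\sum_{x\in\cW^+}a_x\chi(x\cdot0)$. For any $w\in\cW$, some integral combination of composites of the $\theta_s$ acts on characters by $\chi(x\cdot0)\mapsto\chi(xw\cdot0)$. Choose $w$ so that $wo$ is not fixed by any of the finitely many elements $x^{-1}ux'\neq1$ with $u\in W$ and $a_xa_{x'}\neq0$. Then the points $xwo$ are $W$-regular and pairwise not $W$-conjugate. So $\sum a_x\chi(xw\cdot(-\rho))\neq0$.

Hence $FL\neq0$ for some composite $F\colon\cB_p\to\cB_o$ of translation functors. Let $G$ be its left adjoint and let $L_0$ be a simple summand of $FL$. Then $GL_0$ is projective and tilting, and it maps onto $L$.
\end{proof}

\begin{prop}\label{prop:HL}
For each indecomposable projective $P\in\cB_p$ there is an integer $d(P)$ such that
\[\eta^i\colon\Hom^{d(P)-i}(P,T(\lambda))\to\Hom^{d(P)+i}(P,T(\lambda))\]
is an isomorphism for all $\lambda$ and all $i\geq0$. If $\Hom(P,P')\neq0$, then $d(P)=d(P')$.
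\end{prop}

\begin{proof}
Take $F$, $G$ and $L_0$ as above, with $P$ a summand of $GL_0$. The functors lift to adjoint graded functors between $\cT_p$ and $\cT_o$. The lift of $F$ is a direct sum of shifts of functors $-\otimes_{R^J}D$, with $D$ as in (S3).

So the functor $\Hom^\bullet(P,-)$ on $\cT_p$ is, up to shift, a summand of a direct sum of shifts of functors $\Hom^\bullet(L_0,-\otimes_{R^J}D)$. By \eqref{eq:hom} its endomorphisms of degree zero are scalars. It is therefore a summand of just one of these, up to a shift.

Since $\cB_o$ is semisimple, all maps of positive degree between indecomposables vanish in $\cT_o$. So the value of this last functor on $T(\lambda)$ is the space $H_z$ of (S3), where $\Psi B_z=L_0$. The endomorphism $\eta$ of $T(\lambda)$ acts on it by the Lefschetz operator. The splitting is natural in $T(\lambda)$, so it commutes with $\eta$. This proves the first claim.

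In particular, $\Hom^\bullet(P,P')$ is symmetric about $d(P)$ and $\Hom^\bullet(P',P)$ is symmetric about $d(P')$. They have the same graded dimension by \eqref{eq:hom}, which proves the second claim.
\end{proof}

\section{Balanced semisimple filtrations}

\subsection*{Monodromy filtrations}

The root of unity is again arbitrary. Filtrations $\{M_i\}_{i\in\ZZ}$ are finite and increasing, with layers $M^i=M_i/M_{i-1}$. The \emph{graded character} of a filtered module in $\cB_p$ is
\[\sum_{i,\nu}[M^i:L(\nu)]\,v^i\,\tN_\nu.\]
The next definition is Hazi's, reindexed and extended to all weights. By Lemma~\ref{lem:KL}, its last condition says that the layers of each $\Delta(\mu)$ are given by the $m^{\mu,\nu}$, up to a shift.

\begin{defn}\label{def:bal}
A filtration $\{T_i\}$ of a tilting module $T$ is a \emph{balanced semisimple filtration} if the following hold.
\begin{enumerate}[label=(B\arabic*)]
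\item Every layer is semisimple.
\item $T_i^\perp=T_{-i-1}$ for some non-degenerate contravariant form on $T$.
\item $T$ has a Weyl filtration such that the filtration induced on each subquotient $\Delta(\mu)$ has graded character $v^jN_\mu$ for some $j$.
\end{enumerate}
\end{defn}

Any module $M\ne0$ has a unique filtration with $\eta M_i\leq M_{i-2}$ and $\eta^i\colon M^i\cong M^{-i}$ for all $i\geq0$. This is its \emph{monodromy filtration} \cite[1.6.1]{Del}. Let $a$ be maximal with $\eta^aM\neq0$. Then $M_a=M$, $M_{a-1}=\ker\eta^a$, $M_{-a}=\eta^aM$ and $M_{-a-1}=0$. If $a>0$, the remaining terms come from the monodromy filtration of $M_{a-1}/M_{-a}$.

\begin{lem}\label{lem:mono}
Suppose the monodromy filtration of $M$ has semisimple layers. Then $M$ has Loewy length $2a+1$. Any filtration $\{M'_i\}$ with semisimple layers and $\dim M'_i=\dim M_i$ for all $i$ is the monodromy filtration.
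\end{lem}

\begin{proof}
Work in a truncated block, and let $P$ be the projective cover of a simple module $L$. The submodule $\eta P$ lies in $\rad P$ and is a quotient of $P$. Since $\Ext^1(L,L)=0$, it lies in $\rad^2P$. By naturality, $\eta V\leq\rad^2V$ for every module $V$. So $\rad^{2a}M\geq\eta^aM\neq0$, and the Loewy length is at least $2a+1$. The monodromy filtration shows that it is at most $2a+1$.

We also get $\eta M'_i\leq\rad^2M'_i\leq M'_{i-2}$. Hence $M'_{-a}\geq\eta^aM=M_{-a}$ and $M'_{a-1}\leq\ker\eta^a=M_{a-1}$. Both inclusions are equalities by dimension. If $a>0$, pass to $M_{a-1}/M_{-a}$ and use induction.
\end{proof}

\subsection*{Proof of the main theorem}

We first show that the monodromy filtration of $T(\lambda)$ satisfies (B1) and (B3), has graded character $\uN_\lambda$, and that (iv) holds. These assertions involve only a truncated block and the action of $\eta$ on tilting modules. The polynomials depend only on $\cW$ and the points of the weights. So by Theorem~\ref{thm:change} we may assume that $l$ is large.

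\smallskip\noindent\emph{Semisimplicity.}
Let $\Gamma=\bigoplus_{P,P'}\Hom^\bullet(P,P')$, summed over the indecomposable projectives of $\cB_p$. The functor $M\mapsto\bigoplus_P\Hom(P,M)$ identifies $\cB_p$ with the finite-dimensional $\Gamma$-modules. By \eqref{eq:hom}, $\Gamma$ is non-negatively graded and $\Gamma_0$ is spanned by the identity maps.

Grade the $\Gamma$-module $T(\lambda)$ by placing $\Hom^j(P,T(\lambda))$ at \emph{height} $d(P)-j$. By the last part of Proposition~\ref{prop:HL}, an element of $\Gamma$ of degree $e$ lowers height by $e$. The same is true of a morphism of degree $e$ between tilting modules. So the parts of height at most $i$ form a filtration by submodules with semisimple layers. By Proposition~\ref{prop:HL} it is the monodromy filtration. This proves (B1). It also shows that the single factor $L(\lambda)$ has height $0$.

\smallskip\noindent\emph{Weyl subquotients.}
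The canonical Weyl and dual Weyl filtrations of $T(\lambda)$ are defined by the idempotents of $\Gamma$, so they are graded. Grade $\Delta(\mu)$ and $\nabla(\mu)$ as a submodule and a quotient of $T(\mu)$, so that $L(\mu)$ has height $0$. Graded lifts of indecomposable modules are unique up to shift. So after refinement, every subquotient of the two filtrations is a shift of some $\Delta(\mu)$ or $\nabla(\mu)$.

Let the coefficient of $v^j$ in $c_{\mu,\lambda}$ count the copies of $\Delta(\mu)$ in $T(\lambda)$ with head at height $j$. Let the coefficient of $v^j$ in $c'_{\mu,\lambda}$ count the copies of $\nabla(\mu)$ with socle at height $-j$. The usual orthogonality of Weyl and dual Weyl modules, together with \eqref{eq:hom}, gives
\[\sum_\mu c_{\mu,\lambda}\,c'_{\mu,\lambda'}=\gdim\Hom(T(\lambda),T(\lambda'))=\sum_\mu n_{\mu,\lambda}\,n_{\mu,\lambda'}.\]
The matrices $c$, $c'$ and $n$ are unitriangular. By uniqueness of the factorization into lower and upper unitriangular matrices, $c=c'=n$.

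Let $\delta_\mu$ be the graded character of $\Delta(\mu)$. Since $\Delta(\mu)$ is generated by its head, which has height $0$,
\[\delta_\mu\in\tN_\mu+\sum_\nu v^{-1}\ZZ[v^{-1}]\tN_\nu.\]
The element $N_\mu$ lies in the same set. The graded character $\sum_\mu n_{\mu,\lambda}\delta_\mu$ of $T(\lambda)$ is self-dual by Proposition~\ref{prop:HL}, and so is $\uN_\lambda=\sum_\mu n_{\mu,\lambda}N_\mu$.

Suppose by induction that $\delta_\mu=N_\mu$ for all $\mu<\lambda$. Subtracting, we find that $\delta_\lambda-N_\lambda$ is self-dual and lies in $\sum_\nu v^{-1}\ZZ[v^{-1}]\tN_\nu$. So it is zero. This proves (B3) and (iv). It also shows that the graded character of $T(\lambda)$ is $\uN_\lambda=\sum_\nu t_{\nu,\lambda}\tN_\nu$, which is (ii).

\smallskip\noindent\emph{Self-duality and length.}
From here on $l$ is arbitrary. Choose any non-degenerate contravariant form on $T=T(\lambda)$. The filtration $\{T_{-i-1}^\perp\}$ has semisimple layers, of the same dimensions as those of $\{T_i\}$. By Lemma~\ref{lem:mono} the two filtrations coincide, which is (B2). The same lemma gives (iii).

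\smallskip\noindent\emph{Uniqueness.}
Take any balanced semisimple filtration of $T$, and let $\delta$ be its graded character. By (B2), $\delta$ is self-dual. By (B3) and (iv), $\delta=\sum_\mu c_\mu N_\mu$ with $c_\mu\in\NN[v^{\pm1}]$ and $c_\mu(1)=n_{\mu,\lambda}(1)$. Write
\[\delta-\uN_\lambda=\sum_\mu b_\mu\uN_\mu,\]
so that each $b_\mu$ is self-dual.

Suppose $\mu$ is maximal with $b_\mu\neq0$. Then $b_\mu=c_\mu-n_{\mu,\lambda}$, and $b_\mu(1)=0$. If $\mu=\lambda$, then $c_\lambda$ is a self-dual power of $v$, so $b_\lambda=0$. If $\mu\neq\lambda$, then $n_{\mu,\lambda}\in v\ZZ[v]$, so the coefficients of $b_\mu$ in degrees at most $0$ are non-negative. By self-duality all its coefficients are non-negative, and $b_\mu(1)=0$ forces $b_\mu=0$. Both cases are contradictions.

Thus $\delta=\uN_\lambda$, and the filtration has the same layer dimensions as the monodromy filtration. By Lemma~\ref{lem:mono} the two are equal. This completes the proof of (i). \qed

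\begin{rem}
For a reducible root system, $T(\lambda)$ is an outer tensor product, and its monodromy filtration is the tensor product of those of the factors. The polynomials multiply, and the last two steps of the proof are unchanged. So the theorem holds for every semisimple Lie algebra.
\end{rem}

\end{document}
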